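\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Finiteness of Trees in Stationary DLA and the Genealogy of DLA in $\ZZ^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that, almost surely, every tree of stationary diffusion limited aggregation (DLA) in the upper half plane is finite. This confirms a conjecture stated by Procaccia, Ye and Zhang. For DLA grown by the same attachment rule from a point of $\ZZ^d$, $d\ge2$, we prove that the number of descendants of a uniformly chosen particle is tight, that every local limit of the DLA tree is one-ended, and that the infinite branches have mean density zero. We also show that almost sure asymptotic properties of DLA do not depend on the finite seed. The main tool is a finite energy property for DLA: a cube can be filled and rewired, with all but finitely many later particles left in place, at an entropy cost polynomial in its side.
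\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we ask which branches of a diffusion limited aggregate survive. Diffusion limited aggregation (DLA) goes back to Witten and Sander \cite{WS}. Particles arrive from infinity along random walks, one at a time, and each stops when it runs into the aggregate. If the particle that was hit is declared the parent of the new one, the aggregate becomes a tree. Its branches compete for the incoming walks. In simulations nearly all of them are screened by their neighbors and stop growing.

The rigorous results on $\ZZ^d$ concern the occupied set. Kesten \cite{K87a,K87b,K90} bounded the radius after $n$ particles by $O(n^{2/(d+1)})$, with a logarithmic correction when $d=3$. Benjamini and Yadin \cite{BY} carried his method to other graphs and asked about the ends of the aggregate. Eberz-Wagner \cite{EW} found infinitely many holes in the plane, and Dembo and Junge \cite{DJ} recently proved that the edge boundary grows linearly. To our knowledge the tree structure has been analyzed only for DLA on a tree \cite{BPP} and for long range DLA in one dimension \cite{Amir}.

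Following a suggestion of Benjamini, aggregation processes have also been grown from an infinite line, which produces a stationary forest. All trees of this forest are known to be finite for the Eden model \cite{DH,AP}, for a version of internal DLA \cite{BKP}, and for the stationary Hastings--Levitov model \cite{BPT}. These models can be represented by independent passage times or independent conformal maps, and no such representation is known for DLA. Procaccia and Zhang \cite{PZ} introduced the stationary harmonic measure in order to define DLA from a line. Procaccia, Ye and Zhang \cite{PYZ} completed the construction, and stated the conjecture that every tree stops growing in finite time. Here we prove this conjecture, together with counterparts for DLA grown from a point.

We begin with notation. Let $d\ge2$ and let $S_n$ be simple random walk on $\ZZ^d$, with hitting times
$$
\bar\tau_A=\min\{n\ge0: S_n\in A\},\qquad \tau_A=\min\{n\ge1: S_n\in A\}.
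$$
We write $x\sim y$ for nearest neighbors, $\|x\|=\max_i|x_i|$, $B(x,r)=\{y:\|y-x\|\le r\}$, and $U^{+r}=\bigcup_{x\in U}B(x,r)$. A cube of side $K$ is a translate of $\{0,\dots,K-1\}^d$. Two settings are treated together. In the \emph{half space} the walk is absorbed on $\Gamma=\{x_d\le0\}$, aggregates lie in $\{x_d\ge0\}$, and $L_h=\{x_d=h\}$. In the \emph{whole lattice} we put $\Gamma=\emptyset$. For a finite nonempty set $A$ let $\sigma_A=\bar\tau_{A\cup\Gamma}$ and
\begin{equation}\label{def g}
g_A(y)=\begin{cases}
y_d-E_y\big[(S_{\sigma_A})_d\big]&\text{in the half space},\\
P_y(\sigma_A=\infty)&\text{in }\ZZ^d,\ d\ge3,\\
a(y-z)-E_y\big[a(S_{\sigma_A}-z)\big]&\text{in }\ZZ^2.
\end{cases}
\end{equation}
In the last line $a$ is the potential kernel, and the choice of $z\in A$ does not matter.

For $x\in A$ and $y\sim x$, the harmonic measure from infinity of the edge $x\to y$ is proportional to $g_A(y)$; see \cite[Sections 6.5 and 6.6]{LL}. In the half plane $g_A(y)$ equals the stationary harmonic measure $H_A(x\to y)$ of \cite{PZ}. Indeed, the path reversal in \cite[Section 2.1]{PZ} gives $H_A(x\to y)=\lim_N N P_y(\tau_{L_N}<\sigma_A)$, and optional stopping identifies this limit with $g_A(y)$.

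\emph{DLA from a finite seed} $A_0$ is the following Markov chain. Given $A_n$, choose an edge $x\to y$ with $x\in A_n$ with probability proportional to $g_{A_n}(y)$, set $A_{n+1}=A_n\cup\{y\}$, and call $x=\pi(y)$ the parent of $y$. We regard $A_n$ and $A_\infty=\bigcup_nA_n$ as forests with root set $A_0$. The sequence of chosen edges is the \emph{history}, and $\PP_{A}$ is its law when $A_0=A$. In continuous time, the edge $x\to y$ is added to the current aggregate $A$ at rate $g_A(y)$.

\emph{Stationary DLA} $(F_t)_{t\ge0}$ is the increasing family of forests obtained in \cite{PYZ} from the continuous time process in the half plane with seed $[-N,N]\times\{0\}$, by letting $N\to\infty$. We need two facts from \cite[Theorems 1, 2 and 4]{PYZ}. For each $t$:
\begin{enumerate}
\item[(S1)] the law of $F_t$ is invariant under horizontal translations;
\item[(S2)] on every finite set, $F_t$ is the limit in law of time $t$ forests grown from finite seeds contained in $L_0$.
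\end{enumerate}
For $x\in L_0$ let $T_x(t)$ consist of $x$ and its descendants in $F_t$, and let $T_x=\bigcup_tT_x(t)$. Our first main result is the following.

\begin{theorem}\label{thm: finite}
With probability one, all the trees $T_x$, $x\in L_0$, of stationary DLA are finite. In particular each of them stops growing in finite time. Moreover, for $h\ge2$,
$$
P(T_0\cap L_h\ne\emptyset)\le C(\log h)^{-1/14}.
$$
\end{theorem}

\begin{remark}
Throughout, $C$ and $c$ are positive finite constants that depend only on $d$ and may change between occurrences. The proof of Theorem \ref{thm: finite} is written for all $d\ge2$. It applies to any increasing family of forests in the half space that satisfies (S1) and (S2), with the exponent $(d-1)/(6d+2)$ in place of $1/14$.
\end{remark}

The method does not require stationarity. For DLA grown from a point it shows that a typical particle has boundedly many descendants.

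\begin{theorem}\label{thm: descendants}
Consider DLA in $\ZZ^d$, $d\ge2$, with $A_0=\{0\}$. For all $n\ge1$ and $m\ge2$,
$$
E\big|\{v\in A_n: v\text{ has at least $m$ descendants in }A_n\}\big|\le Cn(\log m)^{-c}.
$$
Every subsequential local weak limit of the trees $A_n$, rooted at a uniform vertex, has exactly one end almost surely.
\end{theorem}

Next let $\mathcal B$ be the set of vertices with infinitely many descendants in $A_\infty$. In first passage percolation, estimating the corresponding set is the highways and byways problem; see \cite{AHH,DEP} for results in the plane. For DLA we have

\begin{theorem}\label{thm: backbone}
Consider DLA in $\ZZ^d$, $d\ge2$, with $A_0=\{0\}$. For $R\ge2$,
\begin{equation}\label{backbone space}
E|\mathcal B\cap B(0,R)|\le CR^d(\log R)^{-c}.
\end{equation}
If $d=2$, then for $n\ge2$ also
\begin{equation}\label{backbone time}
E|\mathcal B\cap A_n|\le Cn(\log n)^{-c}.
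\end{equation}
\end{theorem}

We can also compare different seeds. Call two histories $(e_n)$ and $(e'_n)$ equivalent if $e_{n+j}=e_n'$ for some $j\in\ZZ$ and all large $n$. Call an event \emph{asymptotic} if it is a union of equivalence classes. Events concerning growth exponents, the density of $A_\infty$ or the number of ends of the forest are of this kind.

\begin{theorem}\label{thm: seeds}
For any finite nonempty $A,A'\subset\ZZ^d$, the laws $\PP_A$ and $\PP_{A'}$ are mutually absolutely continuous on asymptotic events.
\end{theorem}

These four theorems rest on one coupling. In percolation, finite energy means that the configuration in a box can be changed at bounded cost while everything else is kept. In DLA, changing one site changes the growth rates at distant sites and at all later times. The next theorem shows that the total cost of suppressing these effects is nevertheless finite, uniformly in the aggregate.

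\begin{theorem}[Finite energy]\label{thm: energy}
Let $Q$ be a cube of side $K\ge2$ with $Q^{+4K}\cap\Gamma=\emptyset$. Let $A,A'$ be finite seeds that both meet $Q$ and satisfy $A\setminus Q=A'\setminus Q$. Fix a nearest neighbor spanning forest $\mathcal T$ of $Q$ with root set $A'\cap Q$. Then there are growing forests $(X_k,Y_k)_{k\ge0}$ with $X_0=A$ and $Y_0=A'$, each gaining at most one edge per step, and a random variable $M$ with $E[M]\le CK^{4d+2}$, such that:
\begin{enumerate}[(i)]
\item The history of $X$ has law $\PP_A$. At all but at most $M$ steps, $X$ and $Y$ both gain the same edge.
\item Let $Z_k$ be the forest on $X_k\cup Q$ with root set $A'$ in which vertices of $Q$ take their parents from $\mathcal T$ and all other vertices take their parents from $X_k$. Then $Y_k$ is a subforest of $Z_k$, closed under taking parents, and $|Z_k\setminus Y_k|\le M$.
\item For every event $\cE$ and every $\lambda>0$,
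\begin{equation}\label{entropy}
\lambda\, P(\text{the history of $Y$ lies in }\cE)\le CK^{4d+2}+e^\lambda\,\PP_{A'}(\cE).
\end{equation}
\end{enumerate}
\end{theorem}

If two disjoint long branches pass through $Q$, filling $Q$ joins them into a fork, and a forest has little room for forks. This use of finite energy is the idea of Burton and Keane \cite{BK}; Licea and Newman \cite{LN} argued similarly for geodesics. Our contribution is to make it available for DLA.

\begin{remark}
As in the half plane model of \cite{PZ,PYZ}, our particle stays at the last site it visits before entering the aggregate, so its walk determines its parent. In \cite{K87b,DJ} the particle stops at the first site adjacent to the aggregate, and we do not treat that rule. We expect that the logarithmic rates above can be replaced by powers. Our results do not improve the known bounds on the radius, and they leave open whether the whole aggregate has density zero.
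\end{remark}

The paper is organized as follows. Section \ref{sec: harmonic} contains two estimates on harmonic measure. In Section \ref{sec: coupling} we construct the coupling and prove Theorems \ref{thm: energy} and \ref{thm: seeds}. In Section \ref{sec: trees} we show that long branches rarely meet and deduce Theorem \ref{thm: finite}. Theorems \ref{thm: descendants} and \ref{thm: backbone} are proved in Section \ref{sec: genealogy}.

\section{Properties of the harmonic measure}\label{sec: harmonic}

In each case of \eqref{def g}, the function $g_A$ vanishes on $A\cup\Gamma$ and is harmonic elsewhere. It is nonnegative; in the first and third cases this is Fatou's lemma for a nonnegative martingale. If $A\subset A'$, the strong Markov property at $\sigma_{A'}$ gives, for every $y$,
\begin{equation}\label{difference}
g_A(y)-g_{A'}(y)=\sum_{z\in A'\setminus A}P_y(S_{\sigma_{A'}}=z)\,g_A(z)\ge0 .
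\end{equation}
Here and below, an event that prescribes a hitting position includes the finiteness of the hitting time.

The first lemma bounds the total loss of growth rate caused by adding sites. A half plane version is used in \cite{PYZ} to count discrepancies.

\begin{lemma}\label{lem: flux}
For finite nonempty sets $A\subset A'$,
$$
\sum_{x\in A}\sum_{y\sim x}\big(g_A(y)-g_{A'}(y)\big)\le 2d\sum_{z\in A'\setminus A}g_A(z).
$$
\end{lemma}

\begin{proof}
For $x,z\in A'$, reversing paths gives
$$
\sum_{y\sim x}P_y(S_{\sigma_{A'}}=z)=2d\,P_x(S_{\tau_{A'\cup\Gamma}}=z)=2d\,P_z(S_{\tau_{A'\cup\Gamma}}=x).
$$
The sum of the right side over $x\in A$ is at most $2d$. Now apply \eqref{difference}.
\end{proof}

The second lemma compares $g_A$ with the total rate of growth from a set $U$,
$$
\Phi_A(U)=\sum_{x\in A\cap U}\sum_{y\sim x}g_A(y).
$$

\begin{lemma}\label{lem: local}
Let $q\in A$ and $K\ge2$, and suppose that $B=B(q,4K)$ is disjoint from $\Gamma$.
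\begin{enumerate}[(a)]
\item For $z\in B(q,2K)$ we have $g_A(z)\le C(\log K)\,\Phi_A(B)$.
\item If $A$ contains a path from $q$ to the complement of $B(q,K)$, then $g_A(y)\le CK^{-1/3}\Phi_A(B)$ for every $y\sim q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_B$ be the Green function of the walk killed on leaving $B$, and let $u(z)=E_z[g_A(S_{\bar\tau_{B^c}})]$. Since $g_A$ vanishes on $A$ and is harmonic on $B\setminus A$,
$$
u(z)=g_A(z)+\frac1{2d}\sum_{x\in A\cap B}G_B(z,x)\,\Phi_A(\{x\}),\qquad z\in B.
$$
Thus $u\ge g_A$, and $u$ is nonnegative and harmonic in $B$. By the Harnack inequality \cite[Theorem 6.3.9]{LL}, for every $w\in A\cap B(q,2K)$,
\begin{equation}\label{harnack}
\max_{B(q,2K)}g_A\le Cu(w)\le C\sum_{x\in A\cap B}G_B(w,x)\,\Phi_A(\{x\}).
\end{equation}
Taking $w=q$ and using $G_B\le C\log K$ proves (a).

For (b), let first $d=2$. The discrete Beurling estimate \cite{K87a}, \cite[Section 6.8]{LL} says that the walk from $y$ leaves $B(q,K)$ before hitting the given path with probability at most $CK^{-1/2}$. Optional stopping gives $g_A(y)\le CK^{-1/2}\max_{B(q,2K)}g_A$, and (a) finishes the proof.

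If $d\ge3$, choose $w_1,\dots,w_K$ on the path with $\|w_i-q\|=i$. For every $x$,
$$
\sum_{i=1}^KG_B(w_i,x)\le\sum_{i=1}^K\frac{C}{1+\big|i-\|x-q\|\big|}\le C\log K.
$$
Averaging \eqref{harnack} over $w=w_1,\dots,w_K$ gives $g_A(y)\le CK^{-1}(\log K)\Phi_A(B)$.
\end{proof}

\section{Construction and estimates of the coupling}\label{sec: coupling}

In this section we prove Theorem \ref{thm: energy}. The plan is as follows.
\begin{enumerate}[(i)]
\item The process $Y$ copies $X$ except when the incoming walk is affected by $Q$ or by a site that $Y$ is missing.
\item The growth of $Y$ onto its missing sites is accelerated, so that they are repaired faster than they produce new missing sites.
\item By Lemma \ref{lem: local}, $Q$ affects walks only at a rate controlled by the rate at which $X$ grows near $Q$. There are boundedly many sites near $Q$, so this influence is eventually exhausted.
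\item One Lyapunov function bounds both the number of disagreements and the entropy cost.
\end{enumerate}

\subsection{The transitions}

Suppose that $(X,Y)$ is the current state and $Z$ is the forest defined in Theorem \ref{thm: energy}(ii). Assume that $Y\supset A'$ is a subforest of $Z$ closed under taking parents. This holds initially, since $Z_0=A'\cup Q$. Define
$$
D=Z\setminus Y,\qquad I=\sum_{z\in D}g_Y(z),\qquad J=\sum_{z\in Q}g_X(z).
$$
We call the sites of $D$ missing. None of them lies in $\Gamma$. For a missing site $y$ whose parent in $Z$ belongs to $Y$, let $D(y)$ consist of $y$ and its descendants in $Z$. These sets partition $D$.

The next step is chosen among the following, with probability proportional to its weight.
\begin{itemize}
\item \emph{Shared step.} For $x\in X\cap Y$ and $y\sim x$, with weight $g_Z(y)$, both forests gain the edge $x\to y$.
\item \emph{Solo step.} For $x\in X$ and $y\sim x$, with weight $g_X(y)-g_Z(y)\one_{x\in Y}$, only $X$ gains the edge $x\to y$.
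\item \emph{Repair.} For $y\in D$ whose parent $x$ in $Z$ belongs to $Y$, with weight $7d\sum_{z\in D(y)}g_Y(z)$, only $Y$ gains the edge $x\to y$.
\end{itemize}
The weights are nonnegative by \eqref{difference}. Each step of positive weight preserves our assumption on $Y$. A shared step has $y\notin Z$ and leaves $D$ unchanged. A solo step increases $|D|$ by at most one, and a repair decreases it by one.

The repairs have total weight $7dI$. The solo steps have total weight
\begin{equation}\label{solo}
\sum_{x\in X}\sum_{y\sim x}\big(g_X(y)-g_Z(y)\big)+\sum_{x\in X\setminus Y}\sum_{y\sim x}g_Z(y)\le 2d(I+J).
\end{equation}
Indeed, the first sum is at most $2dJ$ by Lemma \ref{lem: flux}. The second is at most $2dI$, because $g_Z\le g_Y$ and $g_Y$ is harmonic on $X\setminus Y\subset D$. Exchanging $X$ and $Y$, and using $Y\setminus X\subset Q$, we obtain in the same way
\begin{equation}\label{suppressed}
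\sum_{x\in Y}\sum_{y\sim x}\big(g_Y(y)-g_Z(y)\one_{x\in X}\big)\le 2d(I+J).
\end{equation}

\subsection{A Lyapunov function}

For a function $\varphi$ of the steps taken so far, let $\cL\varphi$ be the sum, over all possible next steps, of the weight times the increment of $\varphi$. If $\cL\varphi\le0$ always, then $\varphi$ is a supermartingale.

Fix $q\in A\cap Q$ and let $B=B(q,4K)$. Since $Q\subset B(q,2K)$, Lemma \ref{lem: local}(a) gives a number $b$ with $1\le b\le CK^{d+1}$ such that, in every state,
\begin{equation}\label{choice b}
b\,\Phi_X(B)\ge7dJ .
\end{equation}
Define
$$
W=1+|D|+b\,|B^{+1}\setminus X|.
$$
Its initial value satisfies $W_0\le CK^{2d+1}$.

\begin{lemma}\label{lem: lyapunov}
In every state, $\cL W^2\le-dW(I+J)$.
\end{lemma}

\begin{proof}
A step changes $W$ by $\alpha-\beta$, with $\alpha,\beta$ as follows. We have $\alpha=1$ if a missing site is created, and $\alpha=0$ otherwise. We have $\beta=1$ for a repair, $\beta=b$ if $X$ gains a site of $B^{+1}$, and $\beta=0$ otherwise. Since $W\ge1$ and $\beta\le W$,
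$$
(W+\alpha-\beta)^2-W^2\le W(3\alpha-\beta).
$$
Only solo steps can have $\alpha=1$. The steps in which $X$ gains a site of $B^{+1}$ have total weight at least $\Phi_X(B)$. By \eqref{solo} and \eqref{choice b},
\[
\cL W^2\le W\big(6d(I+J)-7dI-b\,\Phi_X(B)\big)\le-dW(I+J).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm: energy}}

Let $M_k$ be the number of solo steps and repairs among the first $k$ steps. Then $\cL M_k\le9d(I+J)$, so $M_k+9W_k^2$ is a supermartingale by Lemma \ref{lem: lyapunov}. Hence $M=K^d+\lim_kM_k$ satisfies
$$
E[M]\le K^d+9W_0^2\le CK^{4d+2}.
$$
Initially $D\subset Q$, so $|D|\le M$ at all times. This proves (ii). Since $M<\infty$, both histories are infinite. In every state, the steps in which $X$ gains a given edge $x\to y$ with $x\in X$ have total weight $g_X(y)$. So the history of $X$ has law $\PP_A$, which proves (i).

We turn to (iii). For an edge $e=(x\to y)$ with $x\in Y$, let $r_e=g_Y(y)$ be its weight under the DLA rule, and let $r_e'$ be the total weight of the steps in which $Y$ gains $e$. Put
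$$
\psi(r',r)=r'\log(r'/r)-r'+r,\qquad \psi(0,r)=r .
$$
If $e$ is not the edge of a repair, then $r'_e=g_Z(y)\one_{x\in X}\le r_e$, and so $\psi(r_e',r_e)\le r_e-r_e'$. By \eqref{suppressed} these terms add up to at most $2d(I+J)$.

If $e$ is the edge of a repair, each $z\in D(y)$ is joined to $y$ by a path in $D$. The function $g_Y$ is nonnegative and harmonic on $D$, so its values at neighboring sites of $D$ differ by a factor of at most $2d$. Therefore
$$
r_e\le r_e'\le 7d\,|D|\,(2d)^{|D|}\,r_e,
$$
and $\psi(r'_e,r_e)\le C|D|r_e'$. These terms add up to at most $CWI$. In both cases $r_e'>0$ implies $r_e>0$. Altogether, for a constant $C_1$,
\begin{equation}\label{cost}
\sum_e\psi(r_e',r_e)\le C_1W(I+J).
\end{equation}

Suppose first that $\cE$ depends on finitely many edges of the history. For a finite history $\eta$ of positive $\PP_{A'}$-probability, let $f(\eta)\in[1,e^\lambda]$ be the $\PP_{A'}$-expectation of $\exp(\lambda\one_\cE)$ given that the history begins with $\eta$. Let $\eta_k$ be the history of $Y$ up to step $k$. It has positive $\PP_{A'}$-probability, because $r'_e>0$ implies $r_e>0$. Writing $\eta e$ for $\eta$ followed by $e$, and summing over edges with $r_e>0$, we have
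$$
\sum_er_e\Big(\frac{f(\eta_ke)}{f(\eta_k)}-1\Big)=0 .
$$
For all $u>0$ one has $r'\log u\le r(u-1)+\psi(r',r)$, as is seen by optimizing over $u$. Consequently
$$
\cL\log f(\eta_k)=\sum_er'_e\log\frac{f(\eta_ke)}{f(\eta_k)}\le\sum_e\psi(r_e',r_e).
$$
By \eqref{cost} and Lemma \ref{lem: lyapunov}, $\log f(\eta_k)+C_1W_k^2$ is a supermartingale. For all large $k$, $\log f(\eta_k)$ equals $\lambda$ times the indicator that the history of $Y$ lies in $\cE$. So the left side of \eqref{entropy} is at most
$$
C_1W_0^2+\log f(\eta_0)\le C_1W_0^2+e^\lambda\,\PP_{A'}(\cE).
$$
The events satisfying \eqref{entropy} form a monotone class, so \eqref{entropy} holds for all events. \qed

\subsection{Proof of Theorem \ref{thm: seeds}}

Apply Theorem \ref{thm: energy} with a cube $Q$ containing $A\cup A'$. Let $\cE$ be asymptotic with $\PP_{A'}(\cE)=0$. Letting $\lambda\to\infty$ in \eqref{entropy}, we see that almost surely the history of $Y$ is not in $\cE$. By (i) the histories of $X$ and $Y$ are almost surely equivalent, so $\PP_A(\cE)=0$. The roles of $A$ and $A'$ are symmetric. \qed

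\section{Finiteness of trees}\label{sec: trees}

\subsection{Long branches rarely meet}

A \emph{branch of length $m$} in a forest is a path $v_0,\dots,v_m$ in which each vertex is a child of the previous one. A vertex is \emph{$m$-long} if such a branch starts at it. An \emph{$m$-fork} is a vertex with at least two $m$-long children. A cube is \emph{$m$-crowded} if two vertex-disjoint branches of length $m$ start in it. These properties are local, and they persist as the forest grows.

\begin{lemma}\label{lem: forks}
A nearest neighbor forest $F$ has at most $|F\cap U^{+(\ell+1)}|/(\ell+1)$ vertices in $U$ that are $\ell$-forks.
\end{lemma}

\begin{proof}
Restrict $F$ to $U^{+(\ell+1)}$. This preserves the $\ell$-forks in $U$, and we may assume that the restricted forest is finite. Its $\ell$-long vertices form a subforest closed under taking parents. Every $\ell$-fork has at least two children in this subforest, so the subforest has at least as many leaves as there are $\ell$-forks. None of these leaves is an ancestor of another. Hence they start disjoint branches with $\ell+1$ vertices each.
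\end{proof}

From now on, given $m$, we set
\begin{equation}\label{scales}
K=\big\lfloor(\log m)^{1/(6d+2)}\big\rfloor,\qquad \ell=\Big\lfloor\frac m{4K^d}\Big\rfloor .
\end{equation}
Fix $m_0$ so large that for $m\ge m_0$ we have $K\ge2$, $\ell\ge\sqrt m$ and $m\ge(6K)^{d+1}$.

\begin{proposition}\label{prop: crowded}
Consider DLA in $\ZZ^d$ from $\{0\}$, or in the half space from a finite subset of $L_0$. Let $m_0\le m\le n\le\infty$. Let $\cQ$ be a family of disjoint cubes of side $K$, whose union $U$ satisfies $U^{+4K}\cap\Gamma=\emptyset$. Then
$$
\sum_{Q\in\cQ}P(Q\text{ is $m$-crowded in }A_n)\le CK^{-2d}\min\{n,|U^{+m}|\}.
$$
\end{proposition}

\begin{proof}
Fix $Q\in\cQ$ and let $\rho$ be the first step at which the aggregate meets $Q$. On the event $A_n\cap Q\ne\emptyset$, condition on the history up to $\rho$. Then $A_\rho\cap Q$ is a single vertex $q$, which has no children yet. So the branches starting in $Q$ use only edges added after $\rho$, and we may treat $A_\rho$ as a seed. Apply Theorem \ref{thm: energy} with $A=A'=A_\rho$ and with a spanning tree $\mathcal T$ of $Q$ rooted at $q$.

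We claim that if $Q$ is $m$-crowded in $X_k$ and $M\le\ell$, then $Y_k$ has an $\ell$-fork in $Q$. Take either of the two disjoint branches and delete its vertices in $Q$. At most $K^d$ pieces remain, and one of them has at least
$$
\frac{m+1-K^d}{K^d}\ge2\ell+1
$$
vertices. This piece is a branch of $Z_k$, and the parent of its first vertex lies in $Q$. Since $Y_k$ is closed under taking parents, the missing vertices of the piece form a final segment. There are at most $\ell$ of them, so the first vertex of the piece is $\ell$-long in $Y_k$.

We thus obtain two distinct $\ell$-long vertices of $Y_k$ outside $Q$ whose parents lie in $Q$. All their strict ancestors lie in $\mathcal T$. Hence neither is an ancestor of the other, and their last common ancestor is an $\ell$-fork in $Q$. This proves the claim.

If $X_k$ has at most $n-\rho$ edges, then $Y_k\subset X_k\cup Q$ has at most $n-\rho+K^d$ edges. Let $\cE$ be the event that $Q$ contains an $\ell$-fork after $n-\rho+K^d$ edges have been added. The claim, Markov's inequality for $M$, and \eqref{entropy} with $\lambda=\frac12\log m$ bound the conditional probability that $Q$ is $m$-crowded in $A_n$ by
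$$
\frac{CK^{4d+2}}{\ell}+\frac{CK^{4d+2}+2\sqrt m\,\PP_{A_\rho}(\cE)}{\log m}.
$$
Since $\ell\ge\log m\ge K^{6d+2}$, the strong Markov property gives
\begin{multline*}
P(Q\text{ is $m$-crowded in }A_n)\\
\le CK^{-2d}\Big(P(A_n\cap Q\ne\emptyset)+\sqrt m\,P(A_{n+K^d}\text{ has an $\ell$-fork in }Q)\Big).
\end{multline*}
Now sum over $Q\in\cQ$. The first probabilities add up to at most $\min\{n+1,|U|\}$. For the second terms, apply Lemma \ref{lem: forks} to $A_{n+K^d}\setminus\Gamma$. As $\sqrt m\le\ell+1\le m$, they add up to at most $\min\{n+K^d+1,|U^{+m}|\}$. Finally $K^d\le m\le n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: finite}}

Fix $t$ and $h\ge m_0$, and take $m=h$ in \eqref{scales}. Let $\cQ$ be a family of at least $(h/2K)^d$ disjoint cubes of side $K$ in $[h,2h)^d$. By Proposition \ref{prop: crowded} with $n=\infty$, for every finite seed in $L_0$,
$$
\sum_{Q\in\cQ}P(Q\text{ is $h$-crowded in }A_\infty)\le CK^{-2d}h^d .
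$$
The time $t$ forest is contained in $A_\infty$, and being crowded is a local event. By (S2) the same bound holds for $F_t$. Hence some $Q\in\cQ$ satisfies
$$
P(Q\text{ is $h$-crowded in }F_t)\le CK^{-d}.
$$

Let $\chi(x,Q)$ be the probability that $T_x(t)$ has an $h$-long vertex in $Q$. At most $K^d$ trees have such a vertex, and at most one does unless $Q$ is $h$-crowded. Thus
\begin{equation}\label{few trees}
\sum_{x\in L_0}\chi(x,Q)\le1+K^d\cdot CK^{-d}\le C .
\end{equation}
Let $\Lambda=K\ZZ^{d-1}\times\{0\}$. If $T_x(t)$ meets $L_{3h}$, a branch from $x$ to $L_{3h}$ crosses the slab $\bigcup_{w\in\Lambda}(Q+w)$, and its vertices in this slab are $h$-long. By (S1),
$$
P(T_0(t)\cap L_{3h}\ne\emptyset)\le\sum_{w\in\Lambda}\chi(x,Q+w)=\sum_{w\in\Lambda}\chi(x-w,Q)
$$
for every $x\in L_0$. Sum over the $K^{d-1}$ cosets of $\Lambda$ in $L_0$, use \eqref{few trees}, and let $t\to\infty$. This gives
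$$
P(T_0\cap L_{3h}\ne\emptyset)\le CK^{1-d}\le C(\log h)^{-(d-1)/(6d+2)} .
$$
The tail bound of the theorem follows by monotonicity in the height. In particular $T_0$ has finite height almost surely.

It remains to exclude infinite trees of finite height, which we do by mass transport as in \cite{AP}. By (S1) and the disjointness of the trees, for any $z\in L_j$,
$$
E|T_0(t)\cap L_j|=\sum_{x\in L_0}P\big(z\in T_x(t)\big)\le1 .
$$
Letting $t\to\infty$, we see that every level of $T_0$ is almost surely finite. So $T_0$ is almost surely finite. By (S1) the same estimates hold for each $T_x$. \qed

\section{Genealogy of DLA in $\ZZ^d$}\label{sec: genealogy}

In this section $\Gamma=\emptyset$ and $A_0=\{0\}$.

\subsection{Upper bound on the number of long vertices}

Proposition \ref{prop: crowded} controls long branches that come close to one another. For an isolated branch we use Lemma \ref{lem: local}(b): while the branch waits for its next vertex, many other particles attach nearby.

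\begin{proposition}\label{prop: long}
Let $m\ge2$, $1\le n\le\infty$ and $\emptyset\ne U\subset\ZZ^d$, and put $\nu=\min\{n,|U^{+2m}|\}$. Then
$$
E\big|\{v\in U: v\text{ is $m$-long in }A_n\}\big|\le C\nu(\log m)^{-c}.
$$
\end{proposition}

\begin{proof}
The count is at most $\nu$, and it is zero if $n<m$. So we may assume $m_0\le m\le n$, in which case $\nu\ge m$. Take $K$ from \eqref{scales} and put $s=K^{1/6}$. Tile $\ZZ^d$ by cubes of side $K$, and let $\cQ$ consist of the cubes that meet $U$.

Let $j(v)$ be the step at which $v$ is added. For $v\ne0$, let $N(v)$ be the number of steps in the interval $\big(j(\pi(v)),j(v)\big]$ at which the new edge starts in $B(\pi(v),4K)$. Call $v$ \emph{quick} if $N(v)\le s$. Apart from the origin, each vertex to be counted belongs to one of three classes.

\emph{Vertices in $m$-crowded cubes.} By Proposition \ref{prop: crowded} their expected number is at most $K^d\cdot CK^{-2d}\nu$.

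\emph{Quick vertices.} Let $q\in U^{+1}$ be added at a finite step $j(q)\ge(2K+1)^d$, and condition on the history up to that step. From then on the aggregate is connected and is not contained in $B(q,K)$, so Lemma \ref{lem: local}(b) applies. At each later step, given the past and given that the new edge starts in $B(q,4K)$, it starts at $q$ with probability at most $CK^{-1/3}$. A quick child of $q$ is added at one of the first $\lfloor s\rfloor$ such steps. Thus $q$ has at most $CsK^{-1/3}=C/s$ quick children in expectation.

The set $A_n\cap U^{+1}$ has at most $2\nu$ vertices. The vertices added before step $(2K+1)^d$ have at most $CK^d\le C\nu/s$ children in all. So the expected number of quick vertices in $A_n\cap U$ is at most $C\nu/s$.

\emph{Vertices that are $m$-long, are not quick, and lie in a cube $Q\in\cQ$ that is not $m$-crowded.} Of any two $m$-long vertices in $Q$, one is an ancestor of the other, since otherwise they would start disjoint branches. Their intervals $\big(j(\pi(v)),j(v)\big]$ are therefore disjoint. Each step counted by $N(v)$ adds a vertex of $A_n\cap Q^{+(4K+2)}$. Hence $Q$ contains at most $|A_n\cap Q^{+(4K+2)}|/s$ vertices of this class. The sets $Q^{+(4K+2)}$ lie in $U^{+2m}$, and each site belongs to at most $C$ of them. So this class has at most $C\nu/s$ vertices.

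The total is at most $C\nu K^{-1/6}$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm: descendants}}

If $v$ is not $i$-long, all its descendants lie in $B(v,i)$. So a vertex with at least $m$ descendants is $i$-long for $i=\lfloor(m^{1/d}-1)/2\rfloor$. For $i\ge2$ the first assertion follows from Proposition \ref{prop: long} with $U=\ZZ^d$. The remaining, bounded, values of $m$ are covered by increasing $C$.

Let $o_n$ be uniform in $A_n$. Let $\mathcal G_{r,m}$ be the event that some edge within tree distance $r$ of the distinguished vertex separates the tree into two parts with more than $m$ vertices each. This is a local event. In $(A_n,o_n)$ it forces a vertex within distance $r+1$ of $o_n$ to have at least $m$ descendants. Degrees are at most $2d$, so
$$
P\big((A_n,o_n)\in\mathcal G_{r,m}\big)\le C(2d)^{r+2}(\log m)^{-c}.
$$
This bound passes to any local limit. Letting $m\to\infty$ for each $r$, we find that almost surely no edge of the limit tree separates two infinite parts. The limit tree is infinite and locally finite, so it has exactly one end. \qed

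\subsection{Proof of Theorem \ref{thm: backbone}}

Every vertex of $\mathcal B$ starts an infinite branch. Thus \eqref{backbone space} follows from Proposition \ref{prop: long} with $U=B(0,R)$, $m=\lceil R\rceil$ and $n=\infty$.

Now let $d=2$ and $R_n=\max_{x\in A_n}\|x\|$. We need the weak form
\begin{equation}\label{radius}
E[R_n]\le Cn^{3/4}
\end{equation}
of Kesten's bound, and we repeat his path counting argument \cite{K87b} for our attachment rule. Once the aggregate has left $B(0,2r)$, Lemma \ref{lem: local}(b) with $K=r$ shows that any given edge is chosen with probability at most $Cr^{-1/3}$ at each step. If $R_n\ge3r+2$, some branch of length $r$ ending at a site of norm $3r+2$ is grown entirely after that time. There are at most $Cr4^r$ candidates for this branch, and its edges must be added in order. Hence
$$
P(R_n\ge3r+2)\le Cr4^r\binom nr\big(Cr^{-1/3}\big)^r\le Cr\big(Cnr^{-4/3}\big)^r .
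$$
For $r=\lceil C_2n^{3/4}\rceil$ with $C_2$ large, this is at most $Cr2^{-r}$. Since $R_n\le n$, \eqref{radius} follows.

Let $\mathcal W$ be the set of vertices of $\mathcal B\setminus A_n$ whose parent lies in $A_n$. None of them is an ancestor of another, so they start disjoint infinite branches. Each of these branches visits $\{x:\|x\|=R_n+1\}$, and therefore $|\mathcal W|\le8(R_n+1)$. A vertex of $\mathcal B\cap A_n$ that is not $m$-long in $A_n$ is among the $m$ nearest ancestors of a vertex of $\mathcal W$. By Proposition \ref{prop: long} and \eqref{radius},
$$
E|\mathcal B\cap A_n|\le Cn(\log m)^{-c}+Cmn^{3/4}.
$$
The choice $m=\lceil n^{1/8}\rceil$ gives \eqref{backbone time}. \qed

\end{document}
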